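\documentclass[10pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\W}{\mathcal W}
\newcommand{\T}{\mathcal T}
\newcommand{\Fr}{\mathsf F}
\newcommand{\Ve}{\mathsf V}
\newcommand{\Hc}{H_{\rm cusp}}
\newcommand{\Ht}{H_{\rm taut}}

\begin{document}
\title{The Hodge standard conjecture for quaternionic Shimura varieties modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

We prove Grothendieck's {\it standard conjecture of Hodge type} for
a class of varieties of general type in characteristic $p$, of
arbitrary dimension. They are reductions of compact quaternionic
Shimura varieties, and the squares of these reductions. They can
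carry many algebraic classes which {\it do not lift to characteristic
zero}, and their motives are {\it not known to come from abelian
varieties}.

Let $Z$ be smooth and projective of dimension $n$ over
$k=\overline\F_p$. Write $A^i(Z)$ for the $\Q$-span, in $\ell$-adic
cohomology, of the classes of cycles of codimension $i$. The
conjecture ([Gr], [Kl]) says that for every ample class $L$ and every
$i\leq n/2$,
$$
(-1)^i\,y\cdot y\cdot L^{n-2i}>0\quad\text{whenever}\quad
0\ne y\in A^i(Z),\ \ L^{n-2i+1}y=0.\leqno({\rm I})
$$
We write (T) for the Tate conjecture in all codimensions, and (D) for
the equality of numerical and homological equivalence. All our
results hold for every $\ell\ne p$.

Fix a totally real field $F$ of degree $d\geq2$, a totally indefinite
quaternion division algebra $B$ over $F$, and a neat compact open
subgroup $K$ of $(B\otimes\A_f)^\times$. The associated Shimura
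variety is projective of dimension $d$ over $\Q$. Call an odd prime
$p$ {\it good} if $F$ and $B$ are unramified above $p$ and $K=K_pK^p$
with $K_p$ maximal and $K^p$ neat. At such a prime the variety has a
smooth projective reduction over $k$, which we denote by $X$. Our
main examples are those satisfying the following condition, which can
be met for every $F$:
\begin{enumerate}
\item[$(*)$] There is a prime $\q$ of $F$, with $F_\q=\Q_q$, at which
$B$ ramifies; $B$ splits at the other primes above $q$; and $K$
contains a maximal compact subgroup of $(B\otimes\Q_q)^\times$.
\end{enumerate}

\medskip

\noindent{\bf Theorem A} \, {\it Assume $(*)$. For all $p$ in a set of
primes of density one, $X$ satisfies the Hodge standard conjecture
{\rm (I)}, as well as {\rm (T)} and {\rm (D)}.}

\medskip

The interesting primes are those for which the residue degrees
$f_\p$ of the primes $\p\mid p$ of $F$ are all even. Algebraic classes
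then span the fraction $2^{-d}\prod_\p\binom{f_\p}{f_\p/2}$ of the
cuspidal cohomology of $X$. This is $3/8$ for a fourfold at an inert
prime. No non-zero cuspidal class is algebraic in characteristic zero
(see Remark 2.4), so Hodge theory says nothing about the sign in (I).

Grothendieck intended (I) to be applied to the square of a variety,
where it yields a positive involution on the ring of
correspondences. We obtain this case too.

\medskip

\noindent{\bf Theorem B} \, {\it Assume $(*)$. For all $p$ in a set of
primes of density one, $X\times X$ satisfies {\rm (I)}, {\rm (T)} and
{\rm (D)}.}

\medskip

The standard conjectures of Lefschetz and K\"unneth type are
elementary for $X$, because its cohomology is algebraic outside the
middle degree, and they pass to products. So {\it all} the standard
conjectures hold for $X$ and $X\times X$ at these primes. In Sections
1 and 2 we prove sharper forms, Theorems A$'$ and B$'$, which apply to
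any $B$ and $K$ under an explicit condition on the Satake parameters
at $p$.

\medskip

In characteristic $p$, (I) is classical for surfaces. It was proved by
T.~Ito for certain blow-ups of projective space ([It]), by Ancona for
abelian fourfolds, in its numerical form ([An]), and by K.~Ito, T.~Ito
and Koshikawa for squares of K3 surfaces ([IIK]). See [Ha] for
Hermitian hypersurfaces and [LP] for projective bundles over toric
varieties. Milne showed that for abelian varieties it follows from the
Hodge conjecture for CM abelian varieties ([Mi]), a proof of which has
recently been announced ([OAI]). None of this applies to $X$, which
has $H^1=0$ and is not known to be related to an abelian variety by
any correspondence that accounts for its cuspidal cohomology.

The closest earlier work is that of Tian and Xiao ([TX1,2]). For $p$
inert in $F$ they produced the generic Tate classes on $X$ from the
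supersingular locus, and expressed the intersection matrix through
periodic semi-meanders. Liu and Tian described that locus for any
unramified $p$ ([LT]). Xiao and Zhu developed a theory of such cycles,
and of related cohomological correspondences, for many other Shimura
varieties ([XZ]). Thus (T) and (D) in Theorem A are in substance due
to these authors, although we prove them afresh. Their results decide
when the intersection matrix is {\it invertible}. What we add is its
{\it signature}, and the treatment of $X\times X$.

\bigskip

Both theorems come from one construction. For $f\geq1$, let $\W_f$ be
the extended affine symmetric group, that is, the group of bijections
$w$ of $\Z$ with $w(n+f)=w(n)+f$. It contains the shift
$\varphi:n\mapsto n+1$ and, if $f\geq2$, the elements $s_i$
($i\in\Z/f$) which exchange $n$ and $n+1$ for all $n\equiv i$. Let
$t_i$ add $f$ to the integers congruent to $i$ and fix the others.
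Then $\W_f=\Z^f\rtimes{\mathfrak S}_f$, where $\Z^f$ has basis
$t_1,\dots,t_f$, and
$$
t_1=\varphi s_{f-1}\cdots s_1,\qquad \varphi^f=t_1\cdots t_f.\leqno(0.1)
$$
Put $\W=\prod_{\p\mid p}\W_{f_\p}$, and write $\varphi_\p$,
$s_{\p,i}$, $t_{\p,i}$ for the elements of the factor at $\p$. Let
$\Phi_\p:X\to X$ be the partial Frobenius at $\p$, let $T_\p$ be the
Hecke operator, and let $S_\p$ be the central Hecke operator.

\medskip

\noindent{\bf Theorem C} \, {\it Let $p$ be any good prime. The group
$\W$ acts on $H^*(X)$ through algebraic correspondences of degree zero
with real coefficients. The action is compatible with changes of level
and Hecke operators away from $p$, and it has the following
properties.
\begin{enumerate}
\item[(a)] The transpose of $w\in\W$ is $w^{-1}$, and
$\varphi_\p=p^{-f_\p/2}\,\Phi_{\p*}$.
\item[(b)] If all the $f_\p$ are even, then
$$
e:=\prod_{\p\mid p}\ \prod_{i\ {\rm odd}}(s_{\p,i}-1)
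$$
acts through a cycle $\sum_C m_C[C\times C]$, where the $C$ are
subvarieties of $X$ of dimension $d/2$ and the $m_C$ are positive.
\item[(c)] For each $\p\mid p$,
$$
T_\p=p^{f_\p/2}\big(t_{\p,1}+t_{\p,1}^{-1}S_\p\big).
$$
\end{enumerate}}

\medskip

By (c) and the Ramanujan bound for Hilbert modular forms, $\W$ acts on
the cuspidal cohomology through a relatively compact group, at least
when the two Satake parameters are distinct. By (a) it preserves the
intersection form. The form has the right sign on the image of $e$ by
(b), and compactness spreads this sign to all the algebraic classes.
No intersection matrix has to be computed.

The element $s_{\p,i}$ acts as a reflection in a ruled divisor, a
device familiar from Springer theory. The relations among these
reflections are the Temperley--Lieb relations, which underlie the
semi-meanders of [TX2]. Part (c) is a quadratic refinement of the
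Eichler--Shimura relation for partial Frobenius (compare [Ne]). Our
main geometric input is the description of the Goren--Oort divisors
in [TX1]. The last section explains what the method leaves open.

\vskip 0.2in

\section{How Theorem C yields Theorem A}

Fix an isomorphism $\overline\Q_\ell\simeq\C$, trivialize Tate twists,
and take cohomology with coefficients in this field. The tangent
bundle of $X$ is a sum of $d$ line bundles $\T_\tau$ (see Section 3),
which lift over $\C$ to the tangent bundles of the $d$ half planes.
Put $x_\tau=-c_1(\T_\tau)$. By Matsushima--Shimura ([MS]) and smooth
proper base change, there is an orthogonal decomposition
$$
H^*(X)=\Ht\oplus\Hc.\leqno(1.1)
$$
On each connected component, $\Ht$ is the ring
$\C[x_\tau]/(x_\tau^2)$. It has a basis of algebraic classes on which
the intersection form is non-degenerate, so the projectors in (1.1)
are algebraic over $\Q$. The space $\Hc$ lies in degree $d$, and
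$$
\Hc=\bigoplus_{\pi\in\Pi}H_\pi,\qquad H_\pi=\pi^K\otimes V_\pi,\qquad
\dim V_\pi=2^d.\leqno(1.2)
$$
Here $\Pi$ is the finite set of infinite-dimensional automorphic
representations of $B^\times$ of parallel weight $2$, with central
character of finite order, whose finite part has a non-zero space
$\pi^K$ of $K$-fixed vectors. The $\pi^K$ are simple and pairwise
non-isomorphic under the Hecke algebra away from $p$. Hence $\W$
preserves (1.1) and (1.2), and acts on $H_\pi$ through $V_\pi$.

On $H_\pi$ the operators $p^{-f_\p/2}T_\p$ and $S_\p$ are the scalars
$\alpha_{\pi,\p}+\beta_{\pi,\p}$ and $\alpha_{\pi,\p}\beta_{\pi,\p}$,
where $\alpha_{\pi,\p},\beta_{\pi,\p}$ are the unitary Satake
parameters. (Depending on conventions they are the inverses, which
will not matter.) Their product is a root of unity. By the Ramanujan
bound ([Bl]),
$$
|\alpha_{\pi,\p}|=|\beta_{\pi,\p}|=1.\leqno(1.3)
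$$
Put $\gamma_{\pi,\p}=\alpha_{\pi,\p}/\beta_{\pi,\p}$, ordering the
parameters so that this ratio does not change when $\pi$ is twisted.
Let $\pi_1,\dots,\pi_r$ represent the classes in $\Pi$ for twisting by
characters.

We call a good prime $p$ {\bf generic} if, for each $\pi\in\Pi$, the
numbers $\gamma_{\pi,\p}$ ($\p\mid p$) are multiplicatively
independent. We call it {\bf strongly generic} if the whole family
$\gamma_{\pi_a,\p}$ ($1\leq a\leq r$, $\p\mid p$) is multiplicatively
independent.

\medskip

\noindent{\bf Theorem A$'$} \, {\it Let $B$ and $K$ be arbitrary. If
$p$ is generic, then $X$ satisfies {\rm (I)}, {\rm (T)} and {\rm (D)}.}

\medskip

{\it Proof}. The $t_{\p,i}$ are conjugate to $t_{\p,1}$, so Theorem
C(c) gives
$$
(t_{\p,i}-\alpha_{\pi,\p})(t_{\p,i}-\beta_{\pi,\p})=0\quad\text{on }H_\pi.\leqno(1.4)
$$
The two roots are distinct. Therefore $H_\pi$ is the direct sum of the
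joint eigenspaces of the $t_{\p,i}$, which we call {\it weight
spaces}. The $t_{\p,i}$ generate a subgroup of finite index in $\W$.
So by (1.3) the image of $\W$ in ${\rm GL}(V_\pi)$ is relatively
compact, and $V_\pi$ has a $\W$-invariant inner product.

Say that a weight has {\it type} $j=(j_\p)$ if, for each $\p$, exactly
$j_\p$ of the $t_{\p,i}$ act by $\alpha_{\pi,\p}$. The group $\W$
permutes the possible weights of a given type transitively. Let
$H_{\pi,j}$ be the sum of the weight spaces of type $j$.

For sufficiently divisible $N$, the map $(\prod_\p\Phi_\p)^N$ is the
Frobenius endomorphism of $X$ over $\F_{p^N}$. Thus
$\Theta:=(\prod_\p\varphi_\p)^N$ is the Frobenius of $H^d(X)$,
normalized to have weight zero. By (0.1), it acts on $H_{\pi,j}$ as the
scalar
$$
\prod_{\p\mid p}\gamma_{\pi,\p}^{\,(2j_\p-f_\p)N/2f_\p}.\leqno(1.5)
$$
In particular, Frobenius is semisimple on $H^*(X)$. As $p$ is generic,
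(1.5) is a root of unity only if $2j_\p=f_\p$ for all $\p$. Let $M$ be
the sum over $\pi$ of the $H_{\pi,j}$ of this type. It is the space of
Tate classes in $\Hc$. If some $f_\p$ is odd then $M=0$, and the
statements about $M$ below are empty.

We claim that
$$
M'=\C[\W]\,e\,M'\quad\text{for every $\W$-submodule $M'$ of $M$.}\leqno(1.6)
$$
Indeed, $M'$ is generated by weight vectors $v$ on which $t_{\p,i}$ and
$t_{\p,i+1}$ have different eigenvalues, for all $\p$ and all odd $i$.
Expand the product defining $e$. The term $\pm v$ is the only term of
$ev$ with the same weight as $v$. Projection to a weight space is
given by an element of $\C[\W]$, so $v\in\C[\W]ev$, as claimed.

By Theorem C(b), $eM$ lies in the span of the classes $[C]$. Since $\W$
acts through algebraic correspondences, (1.6) shows that $M$ is
spanned by algebraic classes. This proves (T).

As Frobenius is semisimple, the Tate classes of complementary degrees
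pair perfectly. Choose bases for them consisting of cycle classes. The
intersection matrix is rational and invertible. Hence (D) holds, and
$A^i(X)\otimes\C$ maps isomorphically onto the space of Tate classes.
This provides a complex conjugation $y\mapsto\bar y$ on that space,
which preserves $M$ and commutes with $\W$. By Theorem C(a), the
hermitian form
$$
h(y,z)=(-1)^{d/2}\,y\cdot\bar z\qquad(y,z\in M)
$$
is $\W$-invariant.

We show that $h$ is positive definite. We have $e^2=(-2)^{d/2}e$. So
for $0\ne y\in eM$,
$$
(-2)^{d/2}y=ey=\sum_Cm_C\,(y\cdot C)\,[C].
$$
In particular some $y\cdot C$ is non-zero. Intersecting with $\bar y$
gives
$$
2^{d/2}\,h(y,y)=\sum_Cm_C\,|y\cdot C|^2>0.\leqno(1.7)
$$
Now take a $\W$-invariant inner product on $M$, and write
$h(y,z)=\langle Qy,z\rangle$. The operator $Q$ is self-adjoint and
commutes with $\W$. Each of its eigenspaces is a $\W$-submodule, and so
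contains a non-zero vector of $eM$ by (1.6). By (1.7), all the
eigenvalues of $Q$ are positive.

It remains to deduce (I). For $d=2$ it follows from (D) and the Hodge
index theorem, so let $d\geq3$. Then an ample class $L$ lies in $\Ht$.
On a connected component, write $L=\sum_\tau y_\tau$ with
$y_\tau\in\Q x_\tau$. As $L^d>0$, the product of the $y_\tau$ has
positive degree. The $y_\tau$ therefore identify the tautological ring
of the component with the cohomology ring of $(\PP^1)^d$, with $L$
going to an ample class and the degree map scaled by a positive number.
So (I) holds on $\Ht$. Finally, $L\cdot\Hc$ lies in
$H^{d+2}(X)\subset\Ht$ and is orthogonal to $\Ht$, so it vanishes.
Thus (1.1) is stable under $L$, and (I) on the second summand is the
positivity of $h$. \qed

\medskip

Theorem A now follows from the next result, whose proof is Serre's
method of Frobenius tori (see [LaP]).

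\medskip

\noindent{\bf Proposition 1.8} \, {\it Under $(*)$, the strongly generic
primes have density one.}

\medskip

{\it Proof}. By $(*)$, the Jacquet--Langlands transfer of $\pi_a$ is a
twist of the Steinberg representation at $\q$, and is unramified at the
other primes above $q$. Fix a prime $\ell_0\ne q$, and let $\rho_a$ be
the two-dimensional $\ell_0$-adic representation of $G_F$ attached to
$\pi_a$. It is irreducible ([Ta]). By [Ca], the image of inertia at $\q$
contains a non-trivial unipotent element, and $\rho_a$ is unramified at
the other primes above $q$. So the projectivization $\bar\rho_a$ has
Zariski dense image in ${\rm PGL}_2$.

Let $\Sigma_\infty={\rm Hom}(F,\overline\Q)$, and let
${\bf H}={\rm PGL}_2^r$. Inducing $(\bar\rho_1,\dots,\bar\rho_r)$ gives
a homomorphism
$$
R:G_\Q\to{\bf H}^{\Sigma_\infty}\rtimes{\rm Sym}(\Sigma_\infty).
$$
We claim that the Zariski closure of its image contains
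${\bf H}^{\Sigma_\infty}$. Restrict to the Galois closure of $F$. The
component indexed by $(a,\tau)$ is then the conjugate of $\bar\rho_a$ by
$\tau$, and it has dense image. By the lemmas of Goursat and Ribet, it
suffices to show that no two components are equivalent.

Suppose that $\tau\ne\tau'$. Choose a place of $\overline\Q$ which
induces $\q$ through $\tau$. As $F_\q=\Q_q$, it induces another prime
through $\tau'$. Its inertia group has infinite image in the component
$(a,\tau)$ and trivial image in the component $(b,\tau')$, so these are
inequivalent. Suppose next that $(a,\tau)$ and $(b,\tau)$ are equivalent.
After conjugation, $\bar\rho_a$ and $\bar\rho_b$ agree on an open normal
subgroup of $G_F$. For any $g\in G_F$, the element
$\bar\rho_a(g)^{-1}\bar\rho_b(g)$ then centralizes a dense subgroup of
${\rm PGL}_2$, so it is trivial. Hence $\pi_b$ is a twist of $\pi_a$, and
$a=b$. This proves the claim.

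Next we show that only finitely many relations have to be excluded.
The $\gamma_{\pi_a,\p}$ generate a number field of degree bounded
independently of $p$. They are units away from $p$, and all their
conjugates have absolute value $1$. If $v$ is a valuation with $v(p)=1$,
then $|v(\gamma_{\pi_a,\p})|\leq d$, because $p^{f_\p/2}\alpha_{\pi_a,\p}$
and $p^{f_\p/2}\beta_{\pi_a,\p}$ are algebraic integers. So the vectors
$(v(\gamma_{\pi_a,\p}))_{a,\p}$ range over a finite set independent of
$p$. By Kronecker's theorem, a monomial in the $\gamma_{\pi_a,\p}$ is a
root of unity exactly when its exponent vector is orthogonal to these
vectors for all $v\mid p$, and the order of that root of unity is
bounded. Therefore there is a constant $c$ with the following property:
if a good prime $p$ is not strongly generic, then
$$
\prod_{a,\p}\gamma_{\pi_a,\p}^{\,n_{a,\p}}=1\quad\text{for some integers
with } 0<\max|n_{a,\p}|\leq c.\leqno(1.9)
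$$

Consider the coset of ${\bf H}^{\Sigma_\infty}$ over a permutation
$\sigma$. Multiplying the coordinates around each cycle of $\sigma$ maps
this coset onto a product of copies of ${\bf H}$, one for each cycle.
For $R({\rm Frob}_p)$, the cycles correspond to the primes $\p\mid p$,
and the cycle products have eigenvalue ratios
$\gamma_{\pi_a,\p}^{\pm1}$. So (1.9) confines $R({\rm Frob}_p)$ to a
Zariski closed, conjugation invariant set which contains no coset of
${\bf H}^{\Sigma_\infty}$. By the algebraic form of the Chebotarev
theorem ([Ra], Theorem 3), such primes have density zero. \qed

\vskip 0.2in

\section{How Theorem C yields Theorem B}

By Proposition 1.8, it is enough to prove the following.

\medskip

\noindent{\bf Theorem B$'$} \, {\it Let $B$ and $K$ be arbitrary. If $p$
is strongly generic, then $X\times X$ satisfies {\rm (I)}, {\rm (T)} and
{\rm (D)}.}

\medskip

{\it Proof}. Let $H'$ be the sum of the eigenspaces of $\Theta$ on $\Hc$
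with eigenvalue different from $1$, and put $A=\bigoplus_iA^i(X)$. By
Section 1, $H^*(X)$ is the orthogonal sum of $A_\C$ and $H'$. No
eigenvalue of $\Theta$ on $H'$, and no ratio of two distinct
eigenvalues, is a root of unity. By the K\"unneth formula and Poincar\'e
duality, the space of Tate classes on $X\times X$ is therefore
$$
(A_\C\otimes A_\C)\ \oplus\ {\rm End}_\Theta(H').\leqno(2.1)
$$

We first determine the $\W$-module $V_\pi$. By Langlands and Reimann
([La], [Re]; see also [Ne]), the semisimplified Galois representation
on $V_\pi$ is the tensor induction from $G_F$ to $G_\Q$ of the
two-dimensional representation attached to $\pi$, up to normalization.
So the eigenvalue (1.5) has multiplicity $\prod_\p\binom{f_\p}{j_\p}$ in
$V_\pi$. This is also the number of weights of type $j$, and these are
permuted transitively. Hence every weight occurs exactly once, and
$$
H_{\pi,j}=\pi^K\otimes V_{\pi,j},\quad\text{with $V_{\pi,j}$ a simple
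$\W$-module of dimension }\prod_\p\binom{f_\p}{j_\p}.\leqno(2.2)
$$
As $p$ is strongly generic, each eigenspace of $\Theta$ on $H'$ is the
sum of the $H_{\pi,j}$ for one fixed $j$, with $\pi$ running over one
twist class in $\Pi$.

To link the members of a twist class we vary the level. Let $\Xi$ be
the group generated by the idele class characters $\chi$ such that
$\pi\otimes\chi\in\Pi$ for some $\pi\in\Pi$. It is finite, and its
members are unramified above $p$. Put $G=(B\otimes\A_f^p)^\times$. In
the direct limit of the cohomology over all levels prime to $p$, let
$\widetilde H$ be the sum of the isotypic parts of the
$\pi\otimes\chi$, for $\pi\in\Pi$ and $\chi\in\Xi$. Then $G\times\W$ acts
on $\widetilde H$, and the averaging projector $e_K$ has image $\Hc$.

For $\chi\in\Xi$, let $m_\chi$ be multiplication by the locally constant
function $\chi\circ{\rm Nrd}$. These operators give an action of $\Xi$ on
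$\widetilde H$, which permutes the isotypic parts in each twist class
transitively. They commute with each element of $G$ up to a root of
unity. The same holds for $\W$. Indeed, the $s_{\p,i}$ preserve the
connected components by their construction in Section 4, while
$\Phi_\p$ commutes with $G$, which is transitive on the components, and
so multiplies $\chi\circ{\rm Nrd}$ by a constant. Enlarging $N$, we may
assume that the $m_\chi$ commute with $\Theta$.

Each isotypic part of $\widetilde H$ has an inner product invariant
under $G\times\W$, by (1.3), (1.4) and the unitarity of $\pi$. Averaging
over $\Xi$, we get an inner product on $\widetilde H$ for which $G$, $\W$
and the $m_\chi$ are all unitary. Let $\mathcal B\subset{\rm End}(\Hc)$
be the algebra generated by the operators
$$
e_K\,m_\chi\,g\,w\qquad(\chi\in\Xi,\ g\in G,\ w\in\W).\leqno(2.3)
$$
Each of them is induced by an algebraic cycle on $X\times X$ with complex
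coefficients. The conjugate transpose of that cycle induces
$e_Kw^{-1}g^{-1}m_\chi^{-1}$, which is the adjoint of (2.3) for our inner
product.

The algebra $\mathcal B$ contains $\Theta$ in its centre. It acts
irreducibly on each eigenspace of $\Theta$ in $H'$. To see this, note
that by (2.2) the summands $H_{\pi,j}$ of the eigenspace are simple and
pairwise non-isomorphic under the Hecke algebra and $\W$. Moreover, the
$G$-translates of $H_{\pi,j}$ span the whole part of $\widetilde H$ of
type $(\pi,j)$. So for any $\pi'\in\Pi$ in the same class, some operator
$e_Km_\chi g$ maps $H_{\pi,j}$ non-trivially to $H_{\pi',j}$. By
Burnside's theorem, $\mathcal B$ contains ${\rm End}_\Theta(H')$. Hence
(2.1) is spanned by algebraic classes. This is (T), and (D) follows from
the semisimplicity of Frobenius as in Section 1. Consequently,
conjugate transposition is well defined on $\mathcal B$, and it is the
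adjoint for a positive definite inner product.

Now let $L$ be an ample class on $X\times X$. As $H^1(X)=0$, it has the
form $L_1\otimes1+1\otimes L_2$ on each component, with $L_1$ and $L_2$
ample. Any divisor class maps $H'$ to classes which lie in $A_\C$ and are
orthogonal to $A_\C$, hence to zero. So the orthogonal decomposition
(2.1), which is defined over $\Q$, is stable under $L$, and we may check
(I) on each summand.

By Theorem A$'$, on each component of $X$ the space $A_\R$, with its
pairing and an ample class, is an orthogonal sum of shifted copies of
the cohomology of projective spaces, with the signs prescribed by (I).
So (I) on $A\otimes A$ follows from the Hodge--Riemann relations for
products of two projective spaces. A non-zero rational class $u$ in the
second summand is primitive of codimension $d$. The Lefschetz trace
formula ([Kl], 1.3.6) gives
$$
(-1)^d\,u\cdot u={\rm Tr}({}^tu\circ u\mid H'),
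$$
and this is positive because ${}^tu$ is the adjoint of $u$. \qed

\medskip

\noindent{\bf Remark 2.4} \, The proof of (2.2) only needs $p$ to be
generic. When all the $f_\p$ are even, it gives
$\dim M=2^{-d}\prod_\p\binom{f_\p}{f_\p/2}\dim\Hc$. Under $(*)$, the
proof of Proposition 1.8 shows that each tensor induction stays
irreducible on every open subgroup of $G_\Q$. So $\Hc$ contains no
non-zero algebraic class in characteristic zero.

\vskip 0.2in

\section{Correspondences from the Goren--Oort divisors}

Let $p$ be good. It suffices to prove Theorem C for all sufficiently
small $K^p$. Indeed, if ${\rm pr}:X'\to X$ is the covering given by a
normal subgroup of $K^p$, we let $w$ act on $H^*(X)$ as
$({\rm deg\,pr})^{-1}{\rm pr}_*\,w\,{\rm pr}^*$, and (a), (b), (c) are
inherited. From now on $K^p$ is sufficiently small.

Put $\Sigma={\rm Hom}(\mathcal O_F,k)$, and write $\tau+1$ for the
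composite of $\tau$ with Frobenius. The orbits of $\tau\mapsto\tau+1$ are
sets $\Sigma_\p$, which we identify with $\Z/f_\p$. We now state the
known facts about $X$ that we use.

\medskip

{\it Points} ([Zi], [LT]). A point $x\in X(k)$ is represented by an
abelian variety of dimension $2d$ with an action of a maximal order of
$B$, a class of polarizations, and a level structure. Its $p$-divisible
group is the square of a group whose contravariant Dieudonn\'e module is
$\bigoplus_{\tau\in\Sigma}D_\tau$. Each $D_\tau$ is free of rank $2$ over
$W(k)$, and $\Fr D_{\tau-1}\subset D_\tau$ has colength one. Conversely,
any family of lattices $D'_\tau\subset D_\tau[1/p]$ with this last
property defines, through a $p$-power quasi-isogeny, a point of $X(k)$.
We call it a {\it modification} of $x$. Modifications commute with the
Hecke action away from $p$.

\medskip

{\it Partial Frobenius} ([TX1], [Ne]). The Kodaira--Spencer isomorphism
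splits the tangent bundle as $\bigoplus_\tau\T_\tau$, where $\T_\tau$
governs the deformations of the line $\Ve D_{\tau+1}/pD_\tau$ in
$D_\tau/pD_\tau$. The morphism $\Phi_\p$ is finite and bijective, of
degree $p^{f_\p}$. It replaces $D_\tau$ by $\Fr D_{\tau-1}$ for
$\tau\in\Sigma_\p$, and
$$
\ker d\Phi_\p=\bigoplus_{\tau\in\Sigma_\p}\T_\tau.\leqno(3.1)
$$
The $\Phi_\p$ commute, and their product is the Frobenius of $X$ over
$\F_p$, up to an automorphism of finite order coming from the centre.
The operator $S_\p$ is the direct image under the automorphism which
replaces $D_\tau$ by $pD_\tau$ for $\tau\in\Sigma_\p$.

\medskip

{\it Ruled divisors} ([GO]; [TX1], Sections 5 and 6; [LT]). Let
$\tau\in\Sigma_\p$ with $f_\p\geq2$. The condition
$\Fr D_{\tau-1}=\Ve D_{\tau+1}$ defines a smooth divisor $X_\tau$, the zero
scheme of a partial Hasse invariant. One has
$$
TX_\tau=\bigoplus_{\sigma\ne\tau}\T_\sigma|_{X_\tau},\qquad
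[X_\tau]=\tfrac12(p\,x_{\tau-1}-x_\tau).\leqno(3.2)
$$
There is a $\PP^1$-bundle $r_\tau:X_\tau\to R_\tau$ over a smooth
projective variety. The points of the fibre through $x$ correspond
bijectively to the modifications of $x$ which change only $D_\tau$. Thus
they correspond to the lattices strictly between $\Fr D_{\tau-1}$ and
$p^{-1}\Fr D_{\tau-1}$. On such a fibre $P_\tau$,
$$
\deg\T_{\tau-1}=2,\qquad\deg\T_\tau=-2p,\qquad
\deg\T_\sigma=0\quad(\sigma\ne\tau-1,\tau).\leqno(3.3)
$$

\medskip

Let $E_\tau=X_\tau\times_{R_\tau}X_\tau$. It is a smooth subvariety of
$X\times X$ of dimension $d$. We let correspondences act from the first
factor to the second, and we use one letter for a correspondence and for
its operator. If $\iota_\tau$ is the inclusion of $X_\tau$, then
$$
E_\tau=\iota_{\tau*}\,r_\tau^*\,r_{\tau*}\,\iota_\tau^*.\leqno(3.4)
$$

Call a sequence $J=(\tau_1,\dots,\tau_n)$ of distinct indices of this
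kind {\it ordered} if $\tau_b=\tau_a+1$ implies $a<b$. Define the scheme
$$
Z_J=\{(z_0,\dots,z_n)\in X^{n+1}:\ (z_{a-1},z_a)\in E_{\tau_a}
\text{ for }1\leq a\leq n\},
$$
and let $g_J=(z_0,z_n):Z_J\to X\times X$.

\medskip

\noindent{\bf Proposition 3.5} \, {\it Let $J$ be ordered.
\begin{enumerate}
\item[(a)] $Z_J$ is smooth of pure dimension $d$, the map $g_J$ is finite
and unramified, and $E_{\tau_n}\cdots E_{\tau_1}=g_{J*}[Z_J]$.
\item[(b)] At each point of $Z_J$, the kernel of $dz_0$ has dimension
$n$, and $dz_n$ maps it into $\bigoplus_a\T_{\tau_a-1}$.
\end{enumerate}}

\medskip

{\it Proof}. We first find the tangent space of $E_\tau$. The tangent
bundle of a fibre $P_\tau$ has degree $2$ and embeds in
$\bigoplus_{\sigma\ne\tau}\T_\sigma$. By (3.3), it equals $\T_{\tau-1}$.
So $dr_\tau$ identifies $\bigoplus_{\sigma\ne\tau-1,\tau}\T_\sigma$ with
the bundle $r_\tau^*TR_\tau$, which is trivial on $P_\tau$. A line
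subbundle of degree zero in a trivial bundle on $\PP^1$ is constant.
Hence $dr_\tau$ identifies the fibres of each such $\T_\sigma$ at any two
points of $P_\tau$. The tangent space of $E_\tau$ thus consists of the
pairs $(u,u')$ with
$$
u_\tau=u'_\tau=0,\qquad u_\sigma=u'_\sigma\quad(\sigma\ne\tau-1,\tau),\leqno(3.6)
$$
the components $u_{\tau-1}$ and $u'_{\tau-1}$ being arbitrary.

A tangent vector to $Z_J$ is a sequence $(u^0,\dots,u^n)$ whose
consecutive terms satisfy (3.6). These equations involve each $\sigma$
separately. The component at $\sigma$ vanishes on both sides of the step
$\sigma$, may jump freely at the step $\sigma+1$, and is constant across
every other step. There are four cases.
\begin{enumerate}
\item[--] If neither $\sigma$ nor $\sigma+1$ is in $J$, there is one
parameter, $u^0_\sigma=u^n_\sigma$.
\item[--] If only $\sigma$ is in $J$, there is none.
\item[--] If only $\sigma+1$ is in $J$, there are two, $u^0_\sigma$ and
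$u^n_\sigma$.
\item[--] If both are in $J$, the step $\sigma$ comes first. So
$u^0_\sigma=0$, and there is one parameter, $u^n_\sigma$.
\end{enumerate}
The total is $d-n+n=d$. Since $Z_J$ is the intersection of $n$ smooth
subvarieties of codimension $d$ in $X^{n+1}$, the intersection is
transversal. This gives the smoothness and the formula for the
composite. The list shows that a tangent vector is determined by
$(u^0,u^n)$. So $g_J$ is unramified, and it is finite because it is
proper. Part (b) is read off from the same list. \qed

\medskip

We will compare cycles by comparing points. Let $g:Z\to X\times X$ be a
finite map from a smooth variety of pure dimension $d$. Put
$$
\langle g\rangle=\sum_Cn_C[C],
$$
where $C$ runs over the irreducible components of $g(Z)$, and $n_C$ is
the number of points of $Z(k)$ above a general point of $C$. This cycle
depends only on the map $g$ on $k$-points. If $g$ is unramified, then
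$g_*[Z]=\langle g\rangle$.

\medskip

\noindent{\bf Lemma 3.7} \, {\it Let $g$ be as above and unramified, and
let $\Psi$ be $1\times\Phi_\p$ or $\Phi_\p\times\Phi_\p$. If the kernel
of $d(\Psi g)$ has dimension $n$ everywhere, then
$(\Psi g)_*[Z]=p^n\langle\Psi g\rangle$.}

\medskip

{\it Proof}. Let $\mathcal K\supset\mathcal K_1\supset\mathcal K_0$ be
the function fields of a component of $Z$ and of its images under $g$ and
$\Psi g$. The extension $\mathcal K/\mathcal K_1$ is separable. Since
Frobenius factors through $\Psi$, we have
$\mathcal K_1^p\subset\mathcal K_0$. So $[\mathcal K_1:\mathcal K_0]=p^m$,
where $m=\dim\Omega_{\mathcal K_1/\mathcal K_0}=
\dim\Omega_{\mathcal K/\mathcal K_0}=n$. Thus $\Psi g$ has inseparable
degree $p^n$ on every component. \qed

\vskip 0.2in

\section{Proof of parts (a) and (b) of Theorem C}

\noindent{\bf Lemma 4.1} \, {\it The following identities hold on
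$H^*(X)$.
\begin{enumerate}
\item[(i)] $E_\tau^2=-2p\,E_\tau$.
\item[(ii)] $E_\tau E_\sigma=E_\sigma E_\tau$ if $\sigma\ne\tau\pm1$.
\item[(iii)] $E_\tau E_\sigma E_\tau=p^2E_\tau$ if $\sigma=\tau\pm1$ lies
in $\Sigma_\p$ with $f_\p\geq3$.
\item[(iv)] $\Phi_{\p*}E_\tau\Phi_\p^*=p^{f_\p}E_{\tau'}$, where
$\tau'=\tau+1$ if $\tau\in\Sigma_\p$ and $\tau'=\tau$ otherwise.
\end{enumerate}}

\medskip

{\it Proof}. (i) By (3.2), the normal bundle of $X_\tau$ is $\T_\tau$. So
$\iota_\tau^*\iota_{\tau*}$ is multiplication by a class of degree $-2p$
on the fibres of $r_\tau$. Now apply (3.4) and the projection formula.

(ii) We may assume that $\sigma\ne\tau$. Both $(\sigma,\tau)$ and
$(\tau,\sigma)$ are then ordered. The condition defining $X_\tau$ involves
only $D_{\tau\pm1}$, so a change of $D_\sigma$ does not affect it, and the
same holds with $\sigma$ and $\tau$ exchanged. For either order, a point
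of $Z_J$ is therefore a point of $X_\sigma\cap X_\tau$ together with
independent choices of new lattices at $\sigma$ and at $\tau$. The two
cycles $\langle g_J\rangle$ are equal, and Proposition 3.5(a) applies.

(iii) The divisors $X_\tau$ and $X_\sigma$ meet transversally, by (3.2).
Let $a$ and $b$ be the restrictions of $r_\tau$ and $r_\sigma$ to their
intersection. By (3.4),
$$
E_\tau E_\sigma E_\tau=\iota_{\tau*}r_\tau^*\,(a_*b^*b_*a^*)\,r_{\tau*}\iota_\tau^*.
$$
On a fibre $P_\tau$, the divisor $X_{\tau+1}$ is given by
$D_\tau=\Fr^{-1}\Ve D_{\tau+2}$, and $X_{\tau-1}$ is given by
$D_\tau=\Ve^{-1}\Fr D_{\tau-2}$. As $f_\p\geq3$, the right hand sides are
constant on the fibre. So each of these divisors meets $P_\tau$ in at most
one point. By (3.2) and (3.3),
$$
X_{\tau+1}\cdot P_\tau=p^2,\qquad X_{\tau-1}\cdot P_\tau=1.
$$
Hence $a$ and $b$ are finite and bijective, and their degrees are $p^2$
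and $1$ in some order. In particular $b^*$ is an isomorphism, so
$b^*b_*=\deg b$. It follows that $a_*b^*b_*a^*=p^2$.

(iv) By its effect on lattices, $\Phi_\p\times\Phi_\p$ maps $E_\tau$
bijectively onto $E_{\tau'}$. By (3.1) and (3.6), the kernel of its
differential on $E_\tau$ has dimension $f_\p$. Lemma 3.7 gives
$(\Phi_\p\times\Phi_\p)_*[E_\tau]=p^{f_\p}[E_{\tau'}]$, which is the
assertion. \qed

\medskip

For $\tau\in\Sigma_\p$ corresponding to $i\in\Z/f_\p$, we now define
$$
s_{\p,i}=1+p^{-1}E_\tau\quad(f_\p\geq2),\qquad
\varphi_\p=p^{-f_\p/2}\,\Phi_{\p*}.\leqno(4.2)
$$
The group $\W_1$ is freely generated by $\varphi$. For $f\geq2$, the group
$\W_f$ is generated by $\varphi$ and the $s_i$, subject to the relations
$$
s_i^2=1,\qquad\varphi s_i\varphi^{-1}=s_{i+1},\qquad
s_is_j=s_js_i\ \ (j\ne i\pm1),
$$
together with $s_is_{i+1}s_i=s_{i+1}s_is_{i+1}$ if $f\geq3$.

As $\Phi_{\p*}\Phi_\p^*=p^{f_\p}$, the operator $\varphi_\p$ is invertible,
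and its inverse is its transpose $p^{-f_\p/2}\Phi_\p^*$. The first three
relations follow from parts (i), (iv) and (ii) of the lemma. For the last
one, put $\xi=p^{-1}E_\tau$ and $\eta=p^{-1}E_{\tau+1}$. By (i) and (iii),
$$
(1+\xi)(1+\eta)(1+\xi)=1+\xi+\eta+\xi\eta+\eta\xi=(1+\eta)(1+\xi)(1+\eta).
$$
Operators attached to different primes commute, by (ii), (iv) and the
commutation of the $\Phi_\p$. So (4.2) defines an action of $\W$. Each
$E_\tau$ is its own transpose, so the transpose of every generator is its
inverse. This proves (a).

The transition maps and the Hecke translations away from $p$ are finite
\'etale and commute with modifications. So they commute with $\Phi_\p$,
pull $X_\tau$ back to $X_\tau$, and map each fibre of $r_\tau$
isomorphically onto a fibre. Pull-back by them therefore commutes with
the operators (4.2), which is the compatibility asserted in Theorem C.

For (b), let all the $f_\p$ be even, and let $J$ list the $d/2$ odd indices
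in any order. No two of them are adjacent, so $J$ is ordered, and
$$
e=p^{-d/2}\,g_{J*}[Z_J]
$$
by Proposition 3.5. The intersection $X_J=\bigcap_{\tau\in J}X_\tau$ is
smooth of pure dimension $d/2$, by (3.2). As in the proof of (ii), a change
of lattice at one index of $J$ does not affect the conditions at the
others. So for a point of $Z_J$, all the $z_a$ lie in $X_J$, and
consecutive ones are joined by a projective line inside $X_J$. Hence
$g_J(Z_J)$ is contained in the union of the $C\times C$, where $C$ runs
over the components of $X_J$. Each $C\times C$ is irreducible of dimension
$d$, and (b) follows. \qed

\vskip 0.2in

\section{Proof of part (c) of Theorem C}

Fix $\p$, put $f=f_\p$, and drop the index $\p$. Only the lattices at
$\p$ will be modified. It is convenient to move them all into
$D_0[1/p]$ by setting $\Lambda_i=\Fr^{-i}D_i$ for $i\in\Z$. We obtain a
{\it chain}, by which we mean a family of lattices such that
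$$
\Lambda_{i-1}\subset\Lambda_i\ \text{ has colength one},\qquad
\Lambda_{i+f}=\Fr^{-f}\Lambda_i.
$$
Modifications at $\p$ correspond to other chains in the same space. The
divisor $X_i$ is given by $\Lambda_{i-1}=p\Lambda_{i+1}$. The map $\Phi$
replaces $\Lambda_i$ by $\Lambda_{i-1}$, and $S$ replaces it by
$p\Lambda_i$.

We use the following description of the Hecke correspondence modulo $p$.
The moduli space with Iwahori level at $\p$ is proper and flat over
$W(k)$. The points of its special fibre $Y$ are the pairs $(x,\Lambda')$,
where $x\in X(k)$ has chain $\Lambda$, and $\Lambda'$ is a chain with
$\Lambda'_i\subset\Lambda_i$ of colength one for all $i$. The scheme $Y$
is reduced. It is the union of smooth closed subschemes $Y_I$ of pure
dimension $d$, indexed by the subsets $I\subset\Z/f$, no two of which share
a component. The points of $Y_I$ are given by
$$
\Lambda'_i=\Lambda_{i-1}\quad(i\notin I),\qquad
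\Lambda'_{i-1}=p\Lambda_i\quad(i\in I).\leqno(5.1)
$$
This is due to Stamm and Pappas for Hilbert modular varieties ([St], [Pa];
see also [GK], Section 2). The local structure depends only on the
deformation theory of the $p$-divisible groups, which is the same in our
case by Serre--Tate theory and Morita equivalence.

The map $Y\to X\times X$ sends $(x,\Lambda')$ to $x$ and its modification
by $\Lambda'$. It is unramified, by the rigidity of isogenies, and hence
finite. We write $[Y_I]$ for the direct image of $Y_I$. Since cycle classes
are compatible with specialization,
$$
T=\sum_{I\subset\Z/f}[Y_I].\leqno(5.2)
$$

\medskip

\noindent{\bf Lemma 5.3} \, {\it Let $J=\{i_1<\dots<i_n\}$ be a subset of
$\{1,\dots,f-1\}$, and let $I=J+1$. Then
$\Phi_*E_{i_n}\cdots E_{i_1}=p^n\,[Y_I]$.}

\medskip

{\it Proof}. The sequence $J$ is ordered, because it omits $0$. Put
$g=(1\times\Phi)\circ g_J$. By Proposition 3.5(b) and (3.1), the kernel of
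$dg$ has dimension $n$. By Proposition 3.5(a) and Lemma 3.7, the left hand
side is $p^n\langle g\rangle$. So it suffices to give a bijection
$Z_J(k)\to Y_I(k)$ over $X\times X$.

A point of $Z_J$ consists of a point $x$, with chain $\Lambda$, and of
successive changes of the lattices at $i_1,\dots,i_n$. Let $M$ be the final
chain. When the lattice at $i$ is changed, its neighbours are $M_{i-1}$ and
$\Lambda_{i+1}$. So $Z_J(k)$ is the set of pairs $(x,M)$, where $M$ is a
chain such that, for $0\leq i\leq f-1$,
$$
M_i=\Lambda_i\quad(i\notin J),\qquad
M_{i-1}=p\Lambda_{i+1}\subsetneq M_i\subsetneq\Lambda_{i+1}\quad(i\in J).\leqno(5.4)
$$
The second coordinate of $g$ is the modification by the chain
$\Lambda'_{i+1}=M_i$. In terms of $\Lambda'$, the conditions (5.4) say
exactly that each $\Lambda'_{i+1}$ has colength one in $\Lambda_{i+1}$ and
that (5.1) holds. This is the required bijection. \qed

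\medskip

As $J$ varies, $I$ runs over the subsets of $\Z/f$ which do not contain
$1$. Expanding the product in (0.1) by means of (4.2) and Lemma 5.3, we get
$$
U:=\sum_{I\not\ni1}[Y_I]=\Phi_*\,(1+p^{-1}E_{f-1})\cdots(1+p^{-1}E_1)=p^{f/2}\,t_1.\leqno(5.5)
$$
To obtain the other terms of (5.2), send the pair of chains
$(\Lambda,\Lambda')$ to $(\Lambda',p\Lambda)$. This exchanges the two
conditions in (5.1). So it maps $Y_I(k)$ bijectively onto $Y_{I^c}(k)$,
where $I^c$ is the complement of $I$, and it covers the automorphism
$(x,y)\mapsto(y,Sx)$ of $X\times X$. Using part (a), we conclude that
$$
\sum_{I\ni1}[Y_I]={}^tU\circ S=p^{f/2}\,t_1^{-1}S.\leqno(5.6)
$$
Adding (5.5) and (5.6) gives (c). Theorem C, and with it Theorems A and B,
is now proved. \qed

\vskip 0.2in

\section{Concluding remarks}

We have not proved (I) at the primes which are not generic. Under $(*)$
they have density zero. Without $(*)$ they can have positive density, when
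$\Pi$ contains dihedral forms or base changes from subfields of $F$. At
such a prime, some $H_{\pi,j}$ with $2j\ne f$ consists of Tate classes. The
cycles of Theorem C(b) do not reach these classes, and we know neither that
they are algebraic nor what their sign would be.

The same difficulty stops us at the square of $X$. On higher powers, a
product of the eigenvalues (1.5) belonging to several types can equal $1$
without the factors cancelling in pairs. The resulting Tate classes are not
products of classes on $X$ and on $X\times X$, and they call for new cycles.

The argument for positivity uses little that is special to quaternion
algebras. It needs a group of correspondences which preserves the
intersection form, temperedness to make that group bounded, and one family
of cycles whose sign is evident. It would be interesting to find such a
structure for the cycles constructed in [XZ] on other Shimura varieties.

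\vskip 0.2in

\section*{\bf Bibliography}

\begin{description}

\item[{[An]}] G.~Ancona, \emph{Standard conjectures for abelian fourfolds},
Invent. Math. {\bf 223} (2021), 149--212.

\item[{[Bl]}] D.~Blasius, \emph{Hilbert modular forms and the Ramanujan
conjecture}, in {\it Noncommutative geometry and number theory}, Aspects
Math. {\bf E37}, Vieweg (2006), 35--56.

\item[{[Ca]}] H.~Carayol, \emph{Sur les repr\'esentations $\ell$-adiques
associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup.
(4) {\bf 19} (1986), 409--468.

\item[{[GK]}] E.~Goren and P.~Kassaei, \emph{Canonical subgroups over
Hilbert modular varieties}, J. Reine Angew. Math. {\bf 670} (2012), 1--63.

\item[{[GO]}] E.~Goren and F.~Oort, \emph{Stratifications of Hilbert
modular varieties}, J. Algebraic Geom. {\bf 9} (2000), 111--154.

\item[{[Gr]}] A.~Grothendieck, \emph{Standard conjectures on algebraic
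cycles}, in {\it Algebraic Geometry (Bombay, 1968)}, Oxford Univ. Press
(1969), 193--199.

\item[{[Ha]}] S.~Harashita, \emph{An explicit form of the standard
conjecture of Hodge type for Hermitian varieties, with $p$-adic
applications}, arXiv:2610.01731 (2026).

\item[{[IIK]}] K.~Ito, T.~Ito and T.~Koshikawa, \emph{The Hodge standard
conjecture for self-products of K3 surfaces}, J. Algebraic Geom. {\bf 34}
(2025).

\item[{[It]}] T.~Ito, \emph{Weight-monodromy conjecture for $p$-adically
uniformized varieties}, Invent. Math. {\bf 159} (2005), 607--656.

\item[{[Kl]}] S.~Kleiman, \emph{Algebraic cycles and the Weil conjectures},
in {\it Dix expos\'es sur la cohomologie des sch\'emas}, North-Holland
(1968), 359--386.

\item[{[La]}] R.P.~Langlands, \emph{On the zeta-functions of some simple
Shimura varieties}, Canad. J. Math. {\bf 31} (1979), 1121--1216.

\item[{[LaP]}] M.~Larsen and R.~Pink, \emph{A connectedness criterion for
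$\ell$-adic Galois representations}, Israel J. Math. {\bf 97} (1997), 1--10.

\item[{[LP]}] M.~Larson and E.~Partida, \emph{Hodge theory for
combinatorial projective bundles}, arXiv:2604.21925 (2026).

\item[{[LT]}] Y.~Liu and Y.~Tian, \emph{Supersingular locus of Hilbert
modular varieties, arithmetic level raising and Selmer groups}, Algebra
Number Theory {\bf 14} (2020), 2059--2119.

\item[{[MS]}] Y.~Matsushima and G.~Shimura, \emph{On the cohomology groups
attached to certain vector valued differential forms on the product of the
upper half planes}, Ann. of Math. (2) {\bf 78} (1963), 417--449.

\item[{[Mi]}] J.S.~Milne, \emph{Polarizations and Grothendieck's standard
conjectures}, Ann. of Math. (2) {\bf 155} (2002), 599--610.

\item[{[Ne]}] J.~Nekov\'a\v r, \emph{Eichler--Shimura relations and
semisimplicity of \'etale cohomology of quaternionic Shimura varieties},
Ann. Sci. \'Ec. Norm. Sup\'er. (4) {\bf 51} (2018), 1179--1252.

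\item[{[OAI]}] OpenAI, \emph{The rational Hodge conjecture for CM abelian
varieties}, preprint (2026), github.com/openai/math.

\item[{[Pa]}] G.~Pappas, \emph{Arithmetic models for Hilbert modular
varieties}, Compositio Math. {\bf 98} (1995), 43--76.

\item[{[Ra]}] C.S.~Rajan, \emph{On strong multiplicity one for $\ell$-adic
representations}, Internat. Math. Res. Notices (1998), no. 3, 161--172.

\item[{[Re]}] H.~Reimann, {\it The semi-simple zeta function of
quaternionic Shimura varieties}, Lecture Notes in Math. {\bf 1657},
Springer (1997).

\item[{[St]}] H.~Stamm, \emph{On the reduction of the
Hilbert--Blumenthal-moduli scheme with $\Gamma_0(p)$-level structure},
Forum Math. {\bf 9} (1997), 405--455.

\item[{[Ta]}] R.~Taylor, \emph{On Galois representations associated to
Hilbert modular forms II}, in {\it Elliptic curves, modular forms and
Fermat's last theorem}, International Press (1995), 185--191.

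\item[{[TX1]}] Y.~Tian and L.~Xiao, \emph{On Goren--Oort stratification for
quaternionic Shimura varieties}, Compositio Math. {\bf 152} (2016),
2134--2220.

\item[{[TX2]}] Y.~Tian and L.~Xiao, \emph{Tate cycles on some quaternionic
Shimura varieties}, Duke Math. J. {\bf 168} (2019), 1551--1639.

\item[{[XZ]}] L.~Xiao and X.~Zhu, \emph{Cycles on Shimura varieties via
geometric Satake}, arXiv:1707.05700 (2017).

\item[{[Zi]}] T.~Zink, \emph{\"Uber die schlechte Reduktion einiger
Shimuramannigfaltigkeiten}, Compositio Math. {\bf 45} (1982), 15--107.

\end{description}

\end{document}
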